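\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\bB}{\mathbf B}\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}\newcommand{\bS}{\mathbf S}
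\newcommand{\bT}{\mathbf T}\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}

\begin{document}

\title{Puig's conjecture and the dimension of source algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the dimension of a source algebra of a block of a finite group in terms of the order of its defect group. As a consequence, Puig's finiteness conjecture holds for every prime and every defect group. The proof depends on the classification of finite simple groups. It does not assume Donovan's conjecture, which it therefore also proves.
\end{abstract}

\section{Introduction}

Let $p$ be a prime, $k=\overline{\mathbb F}_p$ and $\cO$ the ring of Witt vectors of $k$. If $B$ is a block of $\cO G$ with defect group $D$, then a source algebra of $B$ is the interior $D$-algebra $i\cO Gi$, where $i$ is a primitive idempotent of $B^D$ with $\Br_D(i)\neq0$. It is Morita equivalent to $B$, and it also determines the fusion system of $B$ and the vertices and sources of its modules.

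Donovan's conjecture says that the blocks with a given defect group fall into finitely many Morita equivalence classes. Eaton and Livesey~\cite{EL} reduced it through normal subgroups $N$ satisfying $G=C_D(D\cap N)N$, and proved it for $Q_8\times C_{2^n}$ and $Q_8\times Q_8$. Quaternion defect groups were settled in~\cite{EEKLS}, and two recent preprints of OpenAI~\cite{OA1,OA2} give proofs for all defect groups, over $k$ and over $\cO$. This paper concerns the following stronger statement (see~\cite[Conjecture 6.4.2]{Li}).

\begin{conjecture}[Puig]\label{conj}
Let $D$ be a finite $p$-group. Only finitely many isomorphism classes of interior $D$-algebras occur as source algebras of blocks of finite groups with defect group $D$.
\end{conjecture}

The conjecture is known for cyclic~\cite{Li96} and Klein four~\cite{CEKL} defect groups, and within certain families of groups, among them $p$-solvable groups~\cite{Pu09} and the symmetric and alternating groups and their double covers~\cite{Pu94,Ke96,Ke02}. A Morita equivalence class does not by itself limit the source algebra. For instance, every nilpotent block is Morita equivalent to $\cO D$, while its source algebra involves an endopermutation module whose rank has to be bounded separately. Our main result is:

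\begin{theorem}\label{main}
The rank of a source algebra of a block of a finite group is bounded in terms of the order of its defect groups.
\end{theorem}

Combined with Proposition~\ref{rigid}, this gives:

\begin{theorem}\label{puig}
Conjecture~\ref{conj} holds for every finite $p$-group, over $k$ and over $\cO$.
\end{theorem}

In particular Donovan's conjecture holds over $k$ and $\cO$, and only finitely many modules occur as sources of simple modules in blocks with a given defect group. We do not obtain an explicit bound in Theorem~\ref{main}. The first step is a reduction to quasisimple groups, in which no condition is imposed on extensions of $p$-power index:

\begin{theorem}\label{reduce}
In order to prove Theorem~\ref{main} it suffices to prove the following. If $L$ is quasisimple with centre of order prime to $p$, $P$ is a $p$-group of automorphisms of $L$ fixing a block $b$, and $j$ is a primitive idempotent of $(kLb)^P$, then the composition length of $kLj$ is bounded in terms of $|P|$ and the defect of $b$.
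\end{theorem}

The case $P=1$ of this condition is the boundedness of Cartan invariants. That case is proved in~\cite{OA1}, using Eteve's tilting representations~\cite{Et} in bounded rank and abacus reductions for classical groups. We use no result of~\cite{OA1,OA2}, but our division into cases is similar. The main new argument is the proof of Theorem~\ref{geom}, which treats an arbitrary $P$ by means of the fixed points of $p$-groups on the inverse image of a subgroup under the Lang map. Other antecedents are given where they are used.

The paper is organised as follows. Section~\ref{sec:local} contains general lemmas. In Section~\ref{sec:zero} we treat blocks of defect zero, and in Section~\ref{sec:reduce} we prove Theorem~\ref{reduce}. Groups of Lie type of bounded rank are the subject of Section~\ref{sec:rank}, and classical groups of Sections~\ref{sec:isolated} and~\ref{sec:classical}. Theorems~\ref{main} and~\ref{puig} are proved in Section~\ref{sec:proof}.

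\section{Source algebras and local idempotents}\label{sec:local}

Our general references are~\cite{Li,Th}. The prime $p$ is fixed throughout. The following is attributed to Puig in~\cite[\S38]{Th}; we include a proof.

\begin{proposition}\label{rigid}
For given $D$ and $n$, there are only finitely many isomorphism classes of source algebras of rank $n$ with defect group $D$.
\end{proposition}

\begin{proof}
A source algebra over $\cO$ is determined by its reduction~\cite[(38.8)]{Th}, so we work over $k$. A source algebra $A$ is a permutation $k[D\times D]$-module, so we may fix the underlying $kD$-$kD$-bimodule $V$. The group of bimodule automorphisms of $V$ acts on the affine scheme of associative bimodule maps $V\otimes_{kD}V\to V$. The multiplication $\mu$ of $A$ is a point of this scheme, and its orbit determines $A$ as an interior algebra.

The tangent vectors at $\mu$ are the bimodule maps $f:A\otimes_{kD}A\to A$ which are Hochschild cocycles. Coboundaries of bimodule endomorphisms are tangent to the orbit. Now $\mu$ splits as a map of $A$-$A$-bimodules~\cite[\S6.4]{Li}, so there is $\sum x_a\otimes y_a\in A\otimes_{kD}A$ commuting with $A$ such that $\sum x_ay_a=1$. Every cocycle $f$ is then the coboundary of $z\mapsto\sum x_af(y_a\otimes z)$. Hence the orbit of $\mu$ has the dimension of the tangent space, and is dense in an irreducible component. Each component has at most one dense orbit.
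\end{proof}

Let a finite $p$-group $P$ act on a finite group $G$, and put $\Gamma=G\rtimes P$. For an idempotent $j\in(kG)^P$, the module $kGj$ is a summand of $kG\cong k[\Gamma/P]$. Write $\lambda(j)$ for its composition length as a $kG$-module. We call $j$ \emph{local} if it is primitive in $(kG)^P$ and $\Br_P(j)\ne0$, that is, if $kGj$ is indecomposable with vertex $P$. A local idempotent lies in a $P$-stable block. We write $d(j)$ for the order of a defect group of that block, and set
\[
\kappa(j)=\lambda(j)/d(j).
\]
A class of blocks is \emph{$\lambda$-bounded} if $\lambda(j)$ is bounded in terms of $|P|$ and $d(j)$, for all actions of $p$-groups $P$ and all local $j$ in these blocks. We use the following standard facts, together with Green's indecomposability theorem and the Brauer--Feit bound $l(b)\le k(b)\le|D|^2$.

\begin{enumerate}[(L1)]
\item A primitive idempotent of $(kG)^P$ is an orthogonal sum of at most $|P|$ conjugates of an idempotent which is local for a subgroup of $P$.
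\item A local $j$ is conjugate in $(kG)^P$ to a summand of an idempotent $f\in(kG)^P$ if and only if $\Br_P(f)$ acts nontrivially on the head of $kC_G(P)\Br_P(j)$. So if $H\le G$ is $P$-stable, then $j$ is conjugate to a summand of a local idempotent $j'$ of $kH$. If $H$ contains a normal subgroup of $G$ of index $n$, then $\lambda(j)\le n\lambda(j')$.
\item If $P\le G$ acts by conjugation, $j$ is local and $i$ is a source idempotent of its block, then $\lambda(j)\le\lambda(i)\le\dim ikGi\le\lambda(i)^2$.
\item For a $p$-permutation $kH$-module $M$, the Brauer construction matches the indecomposable summands of $M$ with vertex $Q$ with the indecomposable projective summands of the $k[N_H(Q)/Q]$-module $M(Q)$.
\end{enumerate}

The next lemma is essentially well known.

\begin{lemma}\label{central}
Let $Z\le Z(G)$ be a $P$-stable $p$-subgroup and $\bar G=G/Z$. If $j\in(kG)^P$ is primitive, then so is its image $\bar j\in(k\bar G)^P$, and $j$ is local if and only if $\bar j$ is. In that case $\kappa(j)=\kappa(\bar j)$. Every local idempotent of $k\bar G$ is conjugate to some $\bar j$.
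\end{lemma}

\begin{proof}
We may assume $|Z|=p$, so that $Z\le Z(\Gamma)$. We have $\Br_P(\bar j)=\overline{\Br_P(j)}$, and $kGj$ is filtered by $p$ copies of $k\bar G\bar j$. So it is enough to show that $k\Omega$ and $k[\Omega/Z]$ have equally many indecomposable summands, where $\Omega=\Gamma/P$. We count them by (L4).

Let $Q\le P$. As $Z$ acts freely, $(\Omega/Z)^Q$ is the disjoint union of the sets $\Omega^{Q'}/Z$, where $Q'$ runs over the complements to $Z$ in $QZ$. Hence $k[(\Omega/Z)^Q]$ is the direct sum, over the classes of such $Q'$, of the modules induced from $k[\Omega^{Q'}]_Z$, from $N_\Gamma(Q')/QZ$ to $N_\Gamma(QZ)/QZ$. Both normalizers contain $C_G(Q)$ as a normal subgroup of $p$-power index. By Green's theorem, induction preserves the number of projective summands.

So does the passage from a $kZ$-free module $M$ to $M_Z$. Indeed, let $E$ be an indecomposable projective module. Then $E_Z$ is indecomposable projective, and an embedding $E_Z\to M_Z$ lifts to a map $E\to M$. This map is injective on $E^Z$, hence injective, hence split.
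\end{proof}

\begin{lemma}\label{down}
Let $N\lhd G$ be $P$-stable, with $G/N$ abelian and $G/NZ(G)$ cyclic or of order at most $4$. For each local $j\in(kN)^P$ there is a local $j'\in(kG)^P$, in a block covering that of $j$, with $\kappa(j)\le4d(j)^4\kappa(j')$.
\end{lemma}

\begin{proof}
Let $b$ be the block of $j$ and $M/N=O_{p'}(G/N)$. The $k[N\rtimes P]$-module $kNj$ is a summand of $kM$, hence of $kMj'$ for some local $j'\in(kM)^P$. The block $b'$ of $j'$ covers $b$ and has the same defect. Simple $kM$-modules restrict to $N$ with multiplicities at most $4$, so $\lambda(j)\le4l(b)\lambda_M(j')$, the subscript indicating the group.

By Green's theorem $j'$ remains local in $kG$. If $I$ is the stabilizer of $b'$ in $G$, then $d_G(j')=[I:M]d(j)$, and $b'kGj'=kIj'$ has length $[I:M]\lambda_M(j')$ over $kM$. Simple $kG$-modules are multiplicity free on $M$, so this length is at most $l(b')\lambda_G(j')$.
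\end{proof}

\begin{lemma}\label{product}
Let $P$ permute the factors of $G=G_1\times\dots\times G_t$, and let $j$ be local in the block $b_1\otimes\dots\otimes b_t$. Suppose that $\lambda\le n$ on all idempotents in the $b_i$ which are local for a subgroup of $N_P(G_i)$. Then $\lambda(j)\le|P|(|P|n)^t$.
\end{lemma}

\begin{proof}
Choose primitive decompositions of the $b_i$ in $(kG_i)^{N_P(G_i)}$ which are permuted by $P$. Then $P$ permutes the tensor products of their members. The orbit sums decompose the block, and we apply (L1) and (L2).
\end{proof}

Write $P_S$ for the projective cover of a simple module $S$. A bounded complex is \emph{minimal} if it has no nonzero contractible summand. It is \emph{reduced} if it has no summand $P_S\xrightarrow{\sim}P_S$.

\begin{lemma}\label{complex}
Let $X$ be a bounded complex of $kH$-modules.
\begin{enumerate}[(i)]
\item If $X$ is reduced then, for either sign, the multiplicity of $P_S$ as a summand of $X^i$ is at most $[H^i(X):S]+[X^{i\pm1}:S]$.
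\item Let $X$ be reduced. Suppose that the number of nonzero terms, the length of $H^*(X)$ and the lengths of the $P_S$ which occur are bounded. If the nonprojective part of $X^i$ has bounded length for all $i\ne n$, then every term has bounded length.
\item If $X$ is a minimal complex of $p$-permutation modules, then each $X(Q)$ is reduced over $N_H(Q)/Q$. If moreover every $X(Q)$ has cohomology only in degree $0$, then $X=X^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $P_S^m$ is a summand of $X^i$, then $X^{i-1}$ maps into its radical, since otherwise a summand $P_S\xrightarrow{\sim}P_S$ splits off. So $S^m$ is a quotient of $X^i/dX^{i-1}$. This gives one inequality, and the other is dual.

(ii) Use (i) from the highest degree down to $n+1$, and from the lowest degree up to $n-1$. The length of $X^n$ is at most that of $H^n(X)\oplus X^{n-1}\oplus X^{n+1}$.

(iii) A map between indecomposable $p$-permutation modules with vertex $Q$ is an isomorphism if its Brauer construction at $Q$ is. With (L4), this gives the first claim. For the second, let $Q$ have maximal order among the vertices occurring outside degree $0$. Then $X^i(Q)$ is projective for $i\ne0$, and (i) gives a contradiction in an extreme degree.
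\end{proof}

\section{Blocks of defect zero}\label{sec:zero}

Suppose that $b$ is a $P$-stable block of $kG$ of defect zero with $\Br_P(b)\neq0$. Then $kGb=\End_k(V)$ is a Dade $P$-algebra, and so defines a class $[V]$ in the Dade group $\mathbf D(P)$. For local $j$ in $b$, the module $jV$ is the indecomposable endopermutation module in this class, and $\lambda(j)=\dim jV$.

The group $\mathbf D(P)$ is finitely generated. An element is torsion if its deflation-restriction to every section $C_p\times C_p$ is torsion. The group $\mathbf D(C_p)$ is finite, and $\QQ\otimes\mathbf D(C_p\times C_p)$ is spanned by the class of $\Omega(k)$. For these facts see~\cite{Pu90,BT}. For odd $p$, Salminen~\cite{Sa} reduced the next result to quasisimple groups and treated most of them, also by way of duality.

\begin{theorem}\label{torsion}
The class $[V]$ is torsion. In particular the blocks of defect zero are $\lambda$-bounded.
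\end{theorem}

\begin{proof}
The Brauer quotients of $kGb$ are again blocks of defect zero, so we may assume $P=C_p\times C_p$. The module $V$ extends to a simple $k\Gamma$-module with vertex $P$ and source in $[V]$. If $p=2$, then its block has Klein four defect group and one simple module. By~\cite[Theorem 1.1]{CEKL} such a block has source algebra $kP$, so $[V]=0$.

Let $p$ be odd. We use induction on $[G:Z(G)]$, and may assume that $V$ is faithful for $G$ and that $G$ is nonabelian. Then $Z=Z(G)$ is a central $p'$-subgroup of $\Gamma$. Let $N/Z\le G/Z$ be a minimal normal subgroup of $\Gamma/Z$.

If $V$ is not homogeneous on $N$, then it is induced from a module for an inertia group. We may choose this group to contain $P$, and the module to have vertex $P$ and the same source, so induction applies. If $V$ is homogeneous on $N$ and $N<G$, then Fong's reduction gives an isomorphism of $P$-algebras $kGb\cong kNc\otimes kHb'$. Here $H$ is a central $p'$-extension of $G/N$, and $c$ and $b'$ have defect zero. Induction applies to both factors.

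So let $N=G$. If $G/Z$ is abelian, then it is an irreducible $P$-module, so $P$ acts on $G$ through a cyclic quotient and $[V]$ is torsion. Otherwise $P$ permutes the components of $G$ transitively. If there are several, then $[V]$ is tensor induced from a cyclic subgroup, and again is torsion.

We may thus assume that $G$ is quasisimple and that $P$ acts faithfully. No nontrivial element of $P$ is inner, since $b$ has defect zero and $\Br_P(b)\ne0$. So $P$ embeds in $\Out(G)$. By~\cite[Theorem 2.5.12]{GLS}, the group $G/Z$ has type $A^\epsilon_n$ with $p\mid q-\epsilon$, or $p=3$ and it has type $D_4$, or type $E_6^\epsilon$ with $3\mid q-\epsilon$. It has no exceptional multiplier, and the Sylow $p$-subgroups of its outer automorphism group are metacyclic. We may take $G=K/O_p(Z(K))$, where $K$ is the simply connected group.

We claim that $V^*\cong{}^\alpha V$ for some $\alpha\in\Aut(G)$. Take a regular embedding $K\le\tilde K$, and an irreducible character $\tilde\chi$ of $\tilde K$ over the ordinary character $\chi$ in $b$. The pinned automorphism $\omega$ inducing $-w_0$ on the root datum commutes with the Frobenius map, and sends each Deligne--Lusztig character to its complex conjugate. So ${}^\omega\tilde\chi$ and $\overline{\tilde\chi}$ have the same multiplicities in all Deligne--Lusztig characters. Their Jordan correspondents belong to a group with at most one factor not of type $A$. In classical types, ${}^3D_4$ and $E_6^\epsilon$, unipotent characters are determined by these multiplicities, apart from the pair $E_6^\epsilon[\theta^{\pm1}]$; see~\cite[\S\S4.4, 4.5]{GM}. That pair has positive $3$-defect in the simple group when $3\mid q-\epsilon$. Hence ${}^\omega\tilde\chi=\overline{\tilde\chi}$, and the claim follows from Clifford's theorem.

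Now $\alpha$ normalizes the stabilizer of $V$ in $\Out(G)$. A Sylow $p$-subgroup of this stabilizer has just one subgroup $C_p\times C_p$, so we may choose $\alpha$ to normalize $\Inn(G)P$. Then both $P$ and ${}^\alpha P$ lift to defect groups of $b$ in $\Gamma$, so we may choose $\alpha$ to normalize $P$. Thus ${}^\alpha[V]=-[V]$. Since $\Aut(P)$ acts trivially on $\QQ\otimes\mathbf D(P)$, the class $[V]$ is torsion.
\end{proof}

\section{A reduction theorem for Puig's conjecture}\label{sec:reduce}

\begin{lemma}\label{up}
Let $N\lhd G$ be $P$-stable with $G/N$ abelian. For each local $j\in(kG)^P$ there is a local $j'\in(kN)^P$, in a block covered by that of $j$, such that $\kappa(j)/\kappa(j')$ is bounded in terms of $|P|$ and $d(j')$.
\end{lemma}

\begin{proof}
By (L2) we may suppose that $j$ is a summand of a local $j'$, in a block $b$ of $kN$. If $I$ is the stabilizer of $b$, then $j\in kIb$, and the Fong--Reynolds correspondence preserves $\lambda(j)$ and $d(j)$. So we may assume that $b$ is $G$-stable. If $G/N$ is a $p$-group, then $d(j)=[G:N]d(j')$ and $\lambda(j)\le[G:N]\lambda(j')$, whence $\kappa(j)\le\kappa(j')$. It therefore suffices to treat the case where $G/N$ is a $p'$-group.

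Let $G[b]$ be the group of elements acting as inner automorphisms on $b$. Conjugation by elements of $G$ gives self-equivalences of $b$ with trivial source. By~\cite[Theorem 1.1]{BKL}, the group of these has order bounded in terms of the defect of $b$. So $[G:G[b]]$ is bounded, and by (L2) we may assume $G=G[b]$.

Consider the units of $kGb$ which centralize $N$ and are homogeneous for the $G/N$-grading. They form a central extension of $G/N$ by $Z(kNb)^\times$, which is the product of $k^\times$ and a $p$-group. This extension is nilpotent and locally finite, so it has a finite $P$-stable $p'$-subgroup $X$ mapping onto $G/N$. Then $kGb\cong kNb\otimes S$ as $P$-algebras, where the span $S$ of $X$ is a sum of blocks of $kX$. So $j$ is conjugate to a summand of $j''\otimes\varepsilon$, with $j''$ and $\varepsilon$ local, and $\lambda(j)\le\lambda(j'')\lambda(\varepsilon)$. By Theorem~\ref{torsion}, $\lambda(\varepsilon)$ is bounded.
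\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduce}]
Let $B$ be a block of $kG$ with defect group $D$ and source algebra $A$. We use induction on $|D|$.

First apply the two Fong reductions for as long as possible; each lowers $[G:O_{p'}(Z(G))]$. Passing to the stabilizer of a covered block preserves $A$. If $B$ covers a $G$-stable block $c$ of defect zero of a noncentral normal subgroup $N\ge O_{p'}(Z(G))$, then $B\cong kNc\otimes B'$ as $D$-algebras. Here $B'$ is a block, with defect group $D$, of a central $p'$-extension of $G/N$. By Theorem~\ref{torsion}, $kNc$ has torsion class in $\mathbf D(D)$.

At the end of this process $A$ is a corner of $S\otimes A'$, where $A'$ is a source algebra of the final block and $S$ is a tensor product of Dade algebras with torsion class. By (L2) we may replace $S$ by the primitive Dade algebra in its class. There are only finitely many of these, however many steps were taken. So we may assume that $B$ is quasiprimitive, and that every normal subgroup with a covered block of defect zero is central. By (L3) we must bound $\lambda(i)$ for a source idempotent $i$.

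Suppose $O_p(G)\ne1$. Choose $Z\le O_p(G)\cap Z(D)$ of order $p$ and put $H=C_G(Z)$. This group contains $DC_G(D)$, and also the normal subgroup $C_G(O_p(G))$ of bounded index. By (L2), $\lambda(i)$ is bounded in terms of $\lambda(i')$ for a source idempotent $i'$ of a block of $H$ with defect group $D$. Lemma~\ref{central} and induction, applied to $H/Z$, bound $\lambda(i')$.

Suppose $O_p(G)=1$. Then $F^*(G)=Z(G)E$, where $E$ is the product of components $L_1,\dots,L_t$, each with centre of order prime to $p$. The covered block of each $L_i$ has positive defect, so $p^t\le|D|$. The covered block of $E$ is a block of $L_1\times\dots\times L_t$. By hypothesis and Lemma~\ref{product}, $\lambda$ is bounded on its local idempotents.

Let $G_0$ be the kernel of the action of $G$ on the components, so that $[G:G_0]\le t!$. Outer automorphism groups of simple groups are solvable of bounded derived length, so the same is true of $G_0/E$. Now apply Lemma~\ref{up} along the derived series of $G_0/E$, and (L2) to $G_0\lhd G$.
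\end{proof}

\section{Blocks of groups of Lie type of bounded rank}\label{sec:rank}

Let $\bG$ be a connected reductive group in characteristic $r\ne p$, with Steinberg endomorphism $F$. Put $G=\bG^F$ and $\cL(g)=g^{-1}F(g)$. Cohomology has coefficients in $k$. Fix an $F$-stable Borel subgroup $\bB=\bT\bU$ with $\bT$ $F$-stable, and let $W$ be the Weyl group. For $w\in W$ let
\[
Y_w=\{g\bU:\cL(g)\in\bU\dot w\bU\},\qquad T_w=\bT^{wF},
\]
and let $C_w$ be the minimal complex of projective $kG$-modules representing $R\Gamma_c(Y_w)$. It lies in degrees $0,\dots,2l(w)$. For $\theta:T_w\to k^\times$, let $C_{w,\theta}$ be the summand cut out by the corresponding block $e_\theta$ of $kT_w$.

The \emph{level} of a simple $kG$-module $S$ is the least $l(w)$ such that $P_S$ occurs in $C_w$. We use the following theorem of Bonnaf\'e and Rouquier (\cite[8.10, 8.12]{BR}; see also~\cite[Theorem 3.10]{Du}, where its use for decomposition numbers is explained).

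\begin{enumerate}[(BR)]
\item[(BR)] Every $P_S$ occurs in some $C_w$. If $l(w)$ is the level of $S$, then $P_S$ occurs in no degree of $C_w$ other than $l(w)$.
\end{enumerate}

For bounded complexes of projectives put $\langle X,X'\rangle=\dim H^*((X\otimes_kX')_G)$. This is subadditive on triangles, and $\langle P_{S^*},X\rangle=[H^*(X):S]$. The next proof combines the stratification used for the orthogonality relations with the usual rank one calculation for monodromic sheaves.

\begin{lemma}\label{betti}
For all $v,w\in W$ and all $\theta$, we have $\langle C_w,C_{v,\theta}\rangle\le|T_v|_p\,|W|\,9^{\dim\bU}$.
\end{lemma}

\begin{proof}
Since $\cL^{-1}(\dot w\bU)$ is an affine space bundle over $Y_w$, we must bound the dimension of $H^*_c(\Sigma)e_\theta$, where
\[
\Sigma=G\backslash(\cL^{-1}(\dot w\bU)\times Y_v)\cong\{(z,x\bU)\in\dot w\bU\times\bG/\bU:x^{-1}zF(x)\in\bU\dot v\bU\}.
\]
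Partition $\Sigma$ according to the Bruhat cell of $x$. Write $x=u\dot yt$, with $u\in\bU_y=\bU\cap{}^y\bU^-$ and $t\in\bT$, and substitute $z'=zF(u)$. The Lang covering of $\bT$ gives a $T_v$-covering of $\bB v\bB$. The part of $\Sigma$ indexed by $y$ is its pullback along
\[
\eta:\bU_y\times\dot w\bU\to\bG,\qquad(u,z')\mapsto(u\dot y)^{-1}z'F(\dot y).
\]
The $e_\theta$-part of the sheaf of this covering is filtered by $|T_v|_p$ copies of a local system of rank one. Let $\cF_0$ be its extension by zero to $\bG$. It suffices to show that $\dim H_c^*(\eta^*\cF_0)\le9^{l(y)}$.

Put $m=|T_v|$, which is prime to $r$. Call a constructible complex $\cF$ on $\bG$ \emph{admissible} if it is equivariant for left and right translation through the covering $ut\mapsto ut^m$ of $\bB$. Let $\|\cF\|$ be the largest total dimension of a stalk. Then $\cF_0$ is admissible and $\|\cF_0\|=1$. For a simple root $\alpha$, convolution with $\bU\dot s_\alpha\bU/\bU$ gives an admissible complex $\cF^\alpha$. Its stalk at $g$ is the cohomology with compact support of the pullback of $\cF$ along
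\[
\mathbb A^1\to\bG,\qquad a\mapsto gu_\alpha(a)\dot s_\alpha.
\]
To estimate this stalk we may take $g\in N_\bG(\bT)$. Using $\alpha^\vee$, we see that the pullback is then equivariant for $\mathbb G_m$ acting by $a\mapsto c^{2m}a$. So its cohomology sheaves are lisse and tame on $\mathbb G_m$, and $\mathbb G_m$ contributes at most $2\|\cF\|$. Adding the point $a=0$ gives $\|\cF^\alpha\|\le3\|\cF\|$. The same holds for convolution on the left.

Up to a shift, $R\Gamma_c(\eta^*\cF_0)$ is a stalk of the complex obtained from $\cF_0$ by $l(y)$ convolutions on each side, following reduced expressions for $y$ and $F(y)$. The result follows.
\end{proof}

Until the end of the proof of Theorem~\ref{geom}, ``bounded'' means bounded in terms of $\dim\bG$, the defect of a block $b$ of $kG$, and the order of any $p$-group acting. The statement on Cartan invariants below is also in~\cite{OA1}, with a different proof.

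\begin{proposition}\label{cartan}
The Cartan invariants of $b$ are bounded, as are the lengths of the modules $bH^*_c(Y_w)$.
\end{proposition}

\begin{proof}
We consider the simple modules in $b$ and in the dual block; their number is bounded. Let $S$ be one of them, in the block $b'$ and of level $n$. Choose $v$ of length $n$ and $\theta$ such that $P_S$ occurs in $C=b'C_{v,\theta}$. By (BR), $P_S$ has nonzero coefficient in the Euler characteristic of $C$. Since the Euler characteristic of $C_v$ has a rational character, it follows that $S^*$ also has level $n$.

We first bound $|T_v|_p$. The character of $C$ is $\sum_\xi b'R_v(\theta\xi)$, where $\xi$ runs over the characters of $T_v$ of $p$-power order. The terms of this sum agree on $p$-regular elements, so all of them are nonzero. An irreducible character occurs in $R_v(\theta')$ for at most $|W|$ characters $\theta'$. Hence $|T_v|_p\le|W|k(b')$. By Lemma~\ref{betti}, $\langle C,C_w\rangle$ is bounded for every $w$.

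We now show by induction on $n$ that $\langle P_S,C_w\rangle$ and $\langle P_S,P_{S'}\rangle$ are bounded for all $w$ and all $S,S'$ of level at most $n$. By (BR), the terms $C^i$ with $i\ne n$ involve only modules $P_T$ with $T$ of level less than $n$. For such $T$ and $T'$, the numbers $[H^*(C):T]\le\langle P_{T^*},C_v\rangle$ and $[P_{T'}:T]$ are bounded by induction. Applying Lemma~\ref{complex}(i) from both ends of $C$, we find that $C^i$ has a bounded number of summands for $i\ne n$. Now $P_S$ is a summand of $C^n$, so
\[
\langle P_S,X\rangle\le\langle C,X\rangle+\sum_{i\ne n}\langle C^i,X\rangle
\]
for every $X$. Taking $X=C_w$ bounds $\langle P_S,C_w\rangle$, for all $S$ of level $n$. Then $\langle C,P_{S'}\rangle\le\langle C_v,P_{S'}\rangle$ is bounded for $S'$ of level at most $n$. Finally take $X=P_{S'}$, first with $S'$ of level less than $n$ and then with $S'$ of level $n$.
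\end{proof}

\begin{lemma}\label{parabolic}
Let $\bL\bV$ be a parabolic subgroup of $\bG$ with unipotent radical $\bV$ and $F$-stable Levi complement $\bL$. Let $\bM$ be a connected $F$-stable group with $[\bL,\bL]\le\bM\le\bL$. Then $bH_c^*(\cL^{-1}(\bM\bV))$ has bounded length.
\end{lemma}

\begin{proof}
Let $\bT'\bU'$ be an $F$-stable Borel subgroup of $\bM$, with $\bT'$ an $F$-stable maximal torus. Put $\bU''=\bU'\bV$, a maximal unipotent subgroup of $\bG$. Then $\bM\bV$ is the disjoint union of the sets $\bU'\bT'n\bU''$, where $n$ runs over representatives of the Weyl group of $\bM$. Since $F(\bU')\le\bU''$, multiplication gives an isomorphism
\[
\cL^{-1}(\bT'n\bU'')\times(\bU'\cap{}^n\bU'^-)\cong\cL^{-1}(\bU'\bT'n\bU'').
\]
By Lang's theorem, $\cL^{-1}(\bT'n\bU'')$ is the quotient of $\cL^{-1}(n\bU'')\times\bT'$ by a free action of $A=\bT'^{\,nF}$.

The variety $\cL^{-1}(n\bU'')$ has the cohomology of some $Y_w$, up to a shift. So $bH^*_c(\cL^{-1}(n\bU'')\times\bT')$ has bounded length, by Proposition~\ref{cartan}. The cohomology of the quotient is computed from the homology of $A$ with these coefficients, in a bounded range of degrees. As $A$ is abelian with at most $\dim\bG$ generators, $k$ has a free $kA$-resolution whose terms in that range have bounded rank. The lemma follows.
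\end{proof}

We need two further facts. First, let a $p$-group $Q$ act on $\bG$ by algebraic automorphisms. Then $\bG^Q$ is reductive, and its group of components is a $p$-group of bounded order. This holds by~\cite[\S1]{DM} for $|Q|=p$, and by induction in general. The fixed points of $Q$ on the unipotent radical of a $Q$-stable parabolic subgroup are connected (see also~\cite[\S3.A]{BDR}).

Secondly, let a finite group act on a quasiprojective variety $Y$. Rickard~\cite{Ri} lifts $R\Gamma_c(Y)$ to a complex $G\Gamma_c(Y)$ of $p$-permutation modules, in degrees $0,\dots,2\dim Y$. Its Brauer construction at $Q$ is homotopy equivalent to $G\Gamma_c(Y^Q)$.

\begin{theorem}\label{geom}
Let $P$ act on $\bG$ by algebraic automorphisms commuting with $F$, and let $j\in(kG)^P$ be local. Then $\lambda(j)$ is bounded in terms of $\dim\bG$, $|P|$ and $d(j)$.
\end{theorem}

\begin{proof}
Let $b$ be the block of $j$. For a $p$-subgroup $Q\le\Gamma=G\rtimes P$, put $\bC_Q=(\bG^Q)^\circ$ and $G_Q=\bC_Q^F$. By Green's theorem, $kC_G(P)\Br_P(j)$ is induced from an indecomposable projective $kG_P$-module $P_T$. Call the least level $n$ of such a $T$ the level of $j$. We argue by induction on $|P|$, for all $\bG$ and $b$ at once, and then on $n$. The case $P=1$ is Proposition~\ref{cartan}.

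\emph{Step 1: a variety.} Choose an $F$-stable maximal torus $\bS$ of $\bC_P$ and a Borel subgroup $\bS\bU_0$ of $\bC_P$, with two properties. The relative position of $\bS\bU_0$ and its image under $F$ has length $n$, and $P_T$ occurs in the minimal complex of $\cL^{-1}(\bU_0)\cap\bC_P$. This complex is a shift of some $C_w$ for $\bC_P$, and its degree $n$ becomes degree $n_0=2\dim\bU_0-n$.

A generic cocharacter of $\bS$ which is positive on $\bU_0$ defines a $P$-stable parabolic subgroup $\bL\bV$ of $\bG$, with $\bL=C_\bG(\bS)$ and $\bV^P=\bU_0$. Put $\bM=[\bL,\bL]$. Since $(\bL^P)^\circ=\bS$ is central in $\bL$, the group $\bM^P$ is finite. Let
\[
Y=\cL^{-1}(\bM\bV).
\]
Then $\Gamma$ acts on $Y$, with $G$ acting by left translation and $P$ by automorphisms. Let $X$ be the minimal complex homotopy equivalent to $bG\Gamma_c(Y)$.

\emph{Step 2: fixed points.} Suppose $Y^Q\neq\emptyset$. Then $Q\cap G=1$. If $\bar Q$ is the image of $Q$ in $P$, then $Q={}^g\bar Q$ for each $g\in Y^Q$. The Lang map sends $Y^Q$ into $\bM^{\bar Q}\bV^{\bar Q}$, which has a bounded number of components.

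Take a component meeting $\cL(Y^Q)$, and an element $a\in\bM^{\bar Q}$ in it. By Lang's theorem for $(\bG^{\bar Q})^\circ$, there is $g\in Y^Q$ with $\cL(g)=a$. Since $a$ normalizes $(\bM^{\bar Q})^\circ$ and $\bV^{\bar Q}$, the part of $Y^Q$ over this component is
\[
\{xg:x\in\bG^Q,\ \cL(x)\in{}^g(\bM^{\bar Q})^\circ\cdot{}^g\bV^{\bar Q}\}.
\]
The groups ${}^g(\bL^{\bar Q})^\circ$ and ${}^g(\bM^{\bar Q})^\circ$ are $F$-stable, as $F(g)=ga$. So this part is induced, from $G_Q$ to $C_G(Q)$, from a variety for $\bC_Q$ of the kind in Lemma~\ref{parabolic}.

The block $b$ of $\Gamma$ has bounded defect. Hence $\Br_Q(b)$ is a sum of a bounded number of blocks of $G_Q$, each of bounded defect. Also $G_Q$ is normal, of bounded $p$-power index, in $N_\Gamma(Q)/Q$. We conclude that $H^*(X(Q))$ has bounded length, as do the indecomposable projective modules of $N_\Gamma(Q)/Q$ in $\Br_Q(b)$.

If $\bar Q=P$, then the variety for $\bC_Q$ is $\cL^{-1}({}^g\bU_0)$. As $a\in\bL^P$ normalizes $F(\bU_0)=F(\bV)^P$, we have $F({}^g\bU_0)={}^gF(\bU_0)$. So the relative position again has length $n$. By (BR), (L4) and Lemma~\ref{complex}(iii) we obtain:
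\begin{quote}
$(*)$ If $i\ne n_0$, then each indecomposable summand of $X^i$ with a vertex $Q$ of order $|P|$ is $kGj_1$, for a local $j_1\in(kG)^Q$ of level less than $n$.
\end{quote}
Taking $Q=P$ and $g=a=1$, we see also that $kGj$ is a summand of a term of $X$.

\emph{Step 3: the terms of $X(Q)$ have bounded length.} We prove this by descending induction on $|Q|$. A nonprojective indecomposable summand of $X^i(Q)$ has a vertex $Q'/Q\ne1$, and contributes a nonzero summand to $X^i(Q')$. The group $Q'$ lies in a defect group of $b$ in $\Gamma$, so there is a bounded number of possibilities for it up to conjugacy in $N_\Gamma(Q)$. Hence $X^i(Q)$ has a bounded number of nonprojective summands.

Since $Q'\cap G=1$, such a summand is induced from $kG_Qj_1$, for some local $j_1\in(kG_Q)^{Q'/Q}$. If $Q\ne1$, then $|Q'/Q|<|P|$, and $\lambda(j_1)$ is bounded by the induction on $|P|$. If $Q=1$ and $i\ne n_0$, then $\lambda(j_1)$ is bounded either by that induction or, using $(*)$, by the induction on $n$. In both cases Step 2 and Lemma~\ref{complex}(ii) bound all the terms of $X(Q)$.

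The case $Q=1$ bounds $\lambda(j)$.
\end{proof}

Field automorphisms can be made algebraic by restriction of scalars, a familiar device (compare~\cite{Ru,OA2}). Let $\bG_0$ be a pinned connected reductive group with standard Frobenius map $F_r$, and let $F$ be a Steinberg endomorphism in standard form. Let $\mathcal A$ be the group of abstract automorphisms of $\bG_0$ generated by $(\bG_{0,\rm ad})^F$, by $F_r$, and by the graph automorphisms and exceptional isogenies commuting with $F$. Call the elements of $\mathcal A/\langle F\rangle$ \emph{standard} automorphisms of $\bG_0^F$. If $\bG_0$ is simple and simply connected and $K=\bG_0^F$ is quasisimple, they give all automorphisms of $K/Z(K)$~\cite[Theorem 2.5.4]{GLS}.

\begin{lemma}\label{weil}
Let $P$ be a $p$-group of standard automorphisms. There are a group $\bG\cong\bG_0^m$ with $m\le|P|$, a Steinberg endomorphism $F'$ of $\bG$, and an algebraic action of $P$ commuting with $F'$, such that $\bG^{F'}\cong\bG_0^F$ equivariantly.
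\end{lemma}

\begin{proof}
Let $\tilde P$ be the preimage of $P$ in $\mathcal A$. Its subgroup $P_0$ of algebraic automorphisms embeds in $P$. The quotient $\tilde P/P_0$ is infinite cyclic, generated by an isogeny $\sigma$, and $F\in\sigma^mP_0$ where $m=[P:P_0]$. Let $\bG$ be the group of $P_0$-equivariant maps $f:P\to\bG_0$, with $P$ acting by right translation. Put $(F'f)(x)=\sigma(f(\sigma^{-1}x))$. Then $F'^m$ acts as $F$ on each factor, and $f\mapsto f(1)$ is the required isomorphism.
\end{proof}

For $K$ simply connected as above, write $\bar K=K/O_p(Z(K))$.

\begin{corollary}\label{smallrank}
The blocks of the groups $\bar K$ of any fixed rank, in characteristic other than $p$, are $\lambda$-bounded.
\end{corollary}

\begin{proof}
The order of $Z(K)$ is bounded, and only finitely many $K$ are not quasisimple. Apply Lemmas~\ref{central} and~\ref{weil} and Theorem~\ref{geom}.
\end{proof}

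\section{Isolated blocks of classical groups}\label{sec:isolated}

A block is \emph{isolated} if it lies in the series of a semisimple $p'$-element $s$ whose connected centralizer lies in no proper Levi subgroup. In this section we prove:

\begin{proposition}\label{isolated}
The isolated blocks of the groups $\bar K$ of classical type, in characteristic other than $p$, are $\lambda$-bounded.
\end{proposition}

We use abacus moves as in Scopes~\cite{Sc} and Hiss and Kessar~\cite{HK}. Rather than construct Morita equivalences, we follow local idempotents by means of the next lemma.

\begin{lemma}\label{trace}
Let $\phi\in\Aut(G)$, let $H\le G$ be $\phi$-stable, and let $f\in kG$ be an idempotent fixed by $H$ and $\phi$. Let $P$ be a $p$-subgroup of $G\rtimes\langle\phi\rangle$, and let $j\in(kG)^P$ be local in a block on which $\Tr_H^G(f)$ is invertible. Then, after conjugating $(P,j)$ by an element of $G$, we have $P\le H\langle\phi\rangle$, and $j$ is conjugate to a summand of $fj'$ for some local $j'\in(kH)^P$.
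\end{lemma}

\begin{proof}
We have $\Br_P(\Tr_H^G(f))=\sum\Br_P({}^xf)$, summed over the cosets $xH$ such that $P\le{}^x(H\langle\phi\rangle)$. Some term acts nontrivially on the simple module in (L2), and we may assume that it has $x=1$. Now decompose $1$ in $(kH)^P$ and apply (L2).
\end{proof}

We embed $K$ in a group $\bG_n^F$, where $\bG_n$ has connected centre and simply connected derived subgroup. In type $A$ take $\bG_n=GL_n$. In the other types, start from the usual root datum on $\ZZ^n$. Let $J$ consist of the last simple root, or of the last two in type $D$. For each $\beta\in J$ adjoin two basis vectors $x_\beta,y_\beta$, and replace $\beta$ by $\beta+x_\beta$ and $\beta^\vee$ by $\beta^\vee+y_\beta^*$. This leaves the Cartan matrix unchanged, and defines $\bG_n$.

The graph automorphism of order two in types $A$ and $D$ extends to $\bG_n$. For $t\le n-2$ there is a split Levi subgroup $GL_t(q)\times\bG_{n-t}^F$; in the unitary case we have instead $GL_t(q^2)\times GU_{n-2t}(q)$. The order of $Z(\bG_n)^F$ is independent of $n$, and divides $(q^2-1)^4$.

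Suppose now that $p$ is odd, that $n\ge5$, and that $p\nmid q-\epsilon$ in type $A^\epsilon$. Let $G=\bG_n^F$, let $s$ be an isolated $p'$-element, and let $\bC$ be its centralizer in the dual group. The unipotent characters of $\bC^F$ are those of one of the following: $GL_n(q)$; $GU_n(q)$; a product of at most two groups of type $B$, $C$ or $D$ over $\mathbb F_q$; or one such group over $\mathbb F_{q^2}$. Put $q_0=q^2$ in the second and fourth cases, and $q_0=q$ otherwise.

For each factor we describe partitions or symbols as \emph{labels}. A label $\Lambda$ is a set of \emph{beads} in a set of positions, containing all sufficiently low positions and no sufficiently high ones. It is considered up to translation. There are two commuting permutations $\tau$ and $h$ of the positions.
\begin{itemize}
\item For $GL_n(\epsilon q)$ the set of positions is $\ZZ$. Let $e$ be the order of $\epsilon q$ modulo $p$, and put $h(x)=x-e$. Put $\tau(x)=x-1$ if $\epsilon=1$, and $\tau(x)=x-2$ if $\epsilon=-1$.
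\item For symbols the set of positions is $\ZZ\times\{0,1\}$, and $\tau(x,i)=(x-1,i)$. Let $e$ be the order of $q_0^2$ modulo $p$. Put $h(x,i)=(x-e,i)$ if $q_0^e\equiv1$, and $h(x,i)=(x-e,1-i)$ if $q_0^e\equiv-1$. We also have $\iota(x,i)=(x,1-i)$.
\end{itemize}
The orbits of $\tau$ are the \emph{rows}, and each row of $\Lambda$ defines a partition. The orbits of $h$ are the \emph{runners}; there are at most $2p$ of them. A \emph{hook} of length $i$ is a bead $x$ together with a gap $h^i(x)$. The number of hooks is the \emph{weight}, and sliding all beads down their runners gives the \emph{core}.

Taking one label for each factor, we obtain a character $\chi_\Lambda$ of $G$ in the series $\cE(G,s)$. It is unchanged on applying $\iota$ to a factor. For a degenerate symbol we take the sum of the two associated characters. We need the following facts.

\begin{enumerate}[(J1)]
\item Jordan decomposition is unique and commutes with Harish-Chandra restriction~\cite[\S\S4.4, 4.7]{GM}. The set $\cE(G,s)$ is a basic set for its union of blocks~\cite[Theorem 5.1]{GH}.
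\item Characters of $\cE(G,s)$ in the same block have, in each factor, the same core up to $\iota$. See~\cite{FS82,FS89} and~\cite[Theorems 3.3, 4.1]{CE99}, and also~\cite[Theorem A]{KM}.
\item By the hook formulae~\cite[\S\S4.3, 4.4]{GM}, we have $|G|_p/\chi_\Lambda(1)_p=|Z(G)|_p\prod p^ai_p$. Here $p^a=(q_0^{2e}-1)_p$, and $i$ runs over the lengths of the hooks.
\item Let the rows of a label give partitions $\alpha,\beta$ of total size $m$. Harish-Chandra restriction to a Levi subgroup with factor $GL_t(q_0)$ is given by restricting the character $(\alpha,\beta)$ of $W(B_m)$ to $S_t\times W(B_{m-t})$. For $GL_n(q)$ one restricts from $S_n$ instead~\cite[\S\S3.2, 4.3, 4.4]{GM}. In particular, the coefficient of the Steinberg character of $GL_t(q_0)$ is the sum over all labels obtained by applying $\tau$ to $t$ distinct beads.
\end{enumerate}

Fix a factor, and a label $\Lambda$ for it of weight at most $w$. A position $x$ is \emph{removable} if $x\in\Lambda$ and $\tau x\notin\Lambda$. It is \emph{addable} if $x\notin\Lambda$ and $\tau x\in\Lambda$. For a runner $\rho$, let $t_\rho$ be the number of removable positions on $\rho$ minus the number of addable ones. This depends only on the core, and its sum over a $\tau$-cycle of runners is $-1$ or $-2$.

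If $\tau\rho\ne\rho$, then each pair of a removable and an addable position on $\rho$ gives a hook on $\rho$ or $\tau\rho$, so there are at most $w$ such pairs. Thus $\rho$ has no addable position if $t_\rho>w$. It has at most $w$ removable positions if $t_\rho\le w$, and none if $t_\rho<-w$.

\begin{lemma}\label{move}
Suppose $t_\rho>4w+8$. Put $\cR=\{\rho,\iota\rho\}$ if $\Lambda$ is a symbol with $t_{\iota\rho}>w$, and $\cR=\{\rho\}$ otherwise. Let $t=\sum_{\sigma\in\cR}t_\sigma$, and obtain $\Lambda'$ by applying $\tau$ to the $t$ removable beads on $\cR$. Then:
\begin{enumerate}[(i)]
\item $\Lambda'$ has the same hook lengths as $\Lambda$, its core depends only on that of $\Lambda$, and its partitions have total size at least $7$;
\item $\Lambda'$ is the only label, obtained by applying $\tau$ to $t$ distinct beads of $\Lambda$, whose core agrees with that of $\Lambda'$ up to $\iota$.
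\end{enumerate}
\end{lemma}

\begin{proof}
The sum of the $t_\sigma$ over a cycle is negative, so $\cR$ and $\tau\cR$ are disjoint. There are no addable positions on $\cR$, so the move interchanges the contents of $\sigma$ and $\tau\sigma$ for $\sigma\in\cR$. Also $\Lambda'$ has $t$ addable positions on $\cR$. This proves (i).

Let $\Lambda''$ be a label as in (ii), obtained by moving $m_\sigma$ beads from each runner $\sigma$. Let $m'_\sigma$ be the corresponding numbers for $\Lambda'$. If $m$ is supported on $\cR$, then all the moved beads are removable and $\Lambda''=\Lambda'$.

Suppose that the two cores are equal. Counting beads on each runner shows that $m-m'$ is constant on each $\tau$-cycle. The constants are nonnegative, because $m'$ vanishes somewhere on each cycle. Since $\sum m_\sigma=\sum m'_\sigma$, we get $m=m'$.

Suppose that the cores are interchanged by $\iota$. Counting beads on $\sigma\cup\iota\sigma$ shows that $m_\sigma+m_{\iota\sigma}-m'_\sigma-m'_{\iota\sigma}$ is invariant under $\tau$ and $\iota$. So it is constant, and hence zero. Thus $m$ is supported on $\{\rho,\iota\rho\}$, and we may assume that $\cR=\{\rho\}$ and $m_{\iota\rho}>0$. Note that $t_\rho(\Lambda'')=t_{\iota\rho}(\Lambda')$.

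If $\iota\rho\ne\tau\rho$, then the moved beads are removable, so $m_{\iota\rho}\le w$ and $t_{\iota\rho}\ge-w$. The last equation reads $-t+2m_{\iota\rho}=t_{\iota\rho}$. This gives $t\le3w$, a contradiction.

If $\iota\rho=\tau\rho$, then $e=1$ and these are the only two runners. The equation now reads $-t+4m_{\iota\rho}=t-2$, so $m_{\iota\rho}>2w$. Let $x$ be the integer coordinate of the top bead of the core on $\iota\rho$; the top bead on $\rho$ is higher. All gaps of $\Lambda$ are higher than $x-w$, and its beads on $\iota\rho$ are no higher than $x+w$. A moved bead is higher than some gap, so $m_{\iota\rho}\le2w$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{isolated}]
By Corollary~\ref{smallrank} we may assume that the rank is at least $5$. If $p=2$, or if the type is $A^\epsilon$ and $p\mid q-\epsilon$, then the only isolated block is the principal block; see~\cite[Theorem 21.14]{CE04} and~\cite{FS82}. Its defect bounds the rank. So we are in the situation above, and $|Z(K)|$ and $[G:KZ(G)]$ are prime to $p$. By Theorem~\ref{torsion} we may assume that the given block of $K$ has positive defect.

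By Lemma~\ref{down} it suffices to bound $\lambda(j)$ for a local $j$ in an isolated block $B$ of $G$. Here $d(j)/|Z(G)|_p$ is bounded and greater than $1$. By (J2) and (J3), the total weight $w$ of the labels of $B$ is positive, and $w$ and $p^a$ are bounded. Hence $|Z(G)|_p$ and $d(j)$ are bounded, as is the $p$-part of the order of any classical group of bounded rank over $\mathbb F_q$ or $\mathbb F_{q^2}$.

We may lift $P$ to a subgroup, of bounded order, of $G\rtimes\langle\phi\rangle$. Here $\phi$ is a field automorphism of $p$-power order fixing $B$. By (J1), $\phi$ permutes $\cE(G,s)$, and the classes of split Levi subgroups of $\bC$, through symmetries of the Dynkin diagram of $\bC$ induced by signed permutations. These symmetries form a $2$-group, so $\phi$ fixes all these characters and classes. The same applies at each later stage.

Fix representatives for the cores of $B$, and let $\Lambda$ run over the labels with these cores. We evaluate characters on lifts of idempotents to $\cO$, and show that all the $\chi_\Lambda(j)$ are bounded.

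\emph{Step 1: reducing the cores.} Suppose that Lemma~\ref{move} applies to some factor. The corresponding split Levi subgroup of $\bC$, with factor $GL_t(q_0)$, comes from a standard Levi subgroup $A\times H$ of $G$. Here $A$ is a general linear group and $H=\bG_{n'}^F$ with $5\le n'<n$. Write $s=(z,s')$ accordingly. Then $z$ has centralizer $GL_t(q_0)$ and $s'$ is isolated. Put
\[
f=e_U\,e_\psi\,e_z\,c,
\]
where the four idempotents are as follows.
\begin{itemize}
\item $e_U$ averages over the unipotent radical of the standard parabolic subgroup.
\item $e_\psi$ is a $\phi$-stable Gelfand--Graev idempotent of $A$.
\item $e_z$ is the sum of the blocks of $A$ in the series of $z$.
\item $c$ is the sum of the blocks of $H$ in the series of $s'$ with the cores of $\Lambda'$.
\end{itemize}
Then $f$ is an idempotent fixed by $H$ and $\phi$. The only character in $\cE(A,z)$ not vanishing on $e_\psi$ has the Steinberg character as Jordan correspondent, and it takes the value $1$. So (J1), (J2), (J4) and Lemma~\ref{move}(ii) give
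\[
\chi_\Lambda(fx)=\chi_{\Lambda'}(x)\qquad\text{for all }x\in\cO H.
\]
If $\chi_\Lambda$ is reducible, then its constituents have equal degrees and equal values on $f$. This is because graph automorphisms of the factors of $\bC$ permute them transitively, compatibly with (J4). So the central character of any constituent takes the value $[G:H]\chi_{\Lambda'}(1)/\chi_\Lambda(1)$ on $\Tr_H^G(f)$. This is a unit, by (J3) and Lemma~\ref{move}(i).

Lemma~\ref{trace} now provides a local idempotent $j'$ of $kHc$, for a conjugate of $P$, such that
\[
\chi_\Lambda(j)\le\chi_{\Lambda'}(j')\qquad\text{for all }\Lambda.
\]
No constant is lost in this inequality, and $w$, $p^a$ and $|P|$ are unchanged. We may therefore repeat the step as often as necessary, and assume that $t_\rho\le4w+8$ for every runner of every factor.

\emph{Step 2: the remaining cores.} Now $|t_\rho|$ is bounded for all $\rho$. So within each $\tau$-cycle of runners, the top beads of the core are a bounded distance apart. If the runners form a single cycle, then $n$ is bounded. In that case Lemma~\ref{weil} and Theorem~\ref{geom} bound $\chi_\Lambda(j)$.

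Otherwise there are two cycles in each factor, and each is a row. The partitions in the rows of $\Lambda$ then have bounded size, and their total size in each factor is independent of $\Lambda$. Let $L=A\times H$ be the standard Levi subgroup for which the general linear group $A$ accounts for all these partitions. Thus $A$ has bounded rank. We may assume that $H$ has rank at least $5$, since otherwise $n$ is bounded.

By (J1) and (J4), ${}^*R_L^G\chi_\Lambda$ has a bounded number of constituents. In each of them the character of $H$ has empty partitions. It therefore has no hooks, and lies in a block with central defect group.

The character ${}^*R_L^G\chi_\Lambda$ is supported on one Lusztig series, or on two with equal contributions to its degree. (The second case arises from the two classes of general linear Levi subgroups in a factor of type $D$.) The restriction of $(\alpha,\beta)$ to the symmetric group is induced from $\alpha\otimes\beta$. So (J3) and the hook formula for general linear groups show that $[G:L]\,{}^*R_L^G\chi_\Lambda(1)/\chi_\Lambda(1)$ is a unit. As in Step 1, Lemma~\ref{trace} applies, this time to $L$ and $f=e_U$. It gives a local $j'$ of $kL$ with
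\[
\chi_\Lambda(j)\le({}^*R_L^G\chi_\Lambda)(j').
\]
The right side is bounded. Indeed, Lemma~\ref{weil} and Theorem~\ref{geom} apply to $A$, Lemma~\ref{central} and Theorem~\ref{torsion} apply to $H$, and Lemma~\ref{product} combines them.

\emph{Step 3: conclusion.} Return to the original $B$ and $j$. We have bounded $\chi(j)$ for all $\chi$ in a basic set of $B$, so $\dim jS$ is bounded for every simple module $S$. The case $P=1$ bounds the square decomposition matrix $\Delta$ of the basic set. Let $C$ be the Cartan matrix of $B$. The entries of $\Delta C^{-1}\Delta^{\rm T}$ are the scalar products of these characters over the $p$-regular elements, so they lie in $d(j)^{-1}\ZZ\cap[-1,1]$. There are thus finitely many possibilities for $C$. Since $kGj\cong\bigoplus P_S^{\dim jS}$, we have bounded $\lambda(j)$.
\end{proof}

\section{Arbitrary blocks of classical groups}\label{sec:classical}

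We reduce to isolated blocks by the Bonnaf\'e--Rouquier equivalence. Equivariant forms of it appear in~\cite{Ru,OA1}. The additional point needed here is that its source is torsion.

\begin{proposition}\label{jordan}
Let $\bG$ have connected centre and simply connected derived subgroup, with all simple factors classical. Let $P$ act by algebraic automorphisms commuting with $F$, and let $j\in(kG)^P$ be local, in a block $B$. Then there are an $F$-stable Levi subgroup $\bL$, a $p$-subgroup $R\le G\rtimes P$ of order at most $|P|$ normalizing $\bL$, and a local $j'\in(k\bL^F)^R$, with the following properties. The block of $j'$ is isolated and shares a defect group with $B$, and $\lambda(j)/\lambda(j')$ is bounded in terms of $|P|$.
\end{proposition}

\begin{proof}
Let $B$ lie in the series of $s$. Let $\bL$ be dual to the smallest Levi subgroup containing $C_{\bG^*}(s)$, put $L=\bL^F$, and let $e_s^L$ be the idempotent of the series of $s$ in $L$. The pair $(\bL,e_s^L)$ is determined by $B$ up to $G$-conjugacy. So its stabilizer $N$ in $\Gamma=G\rtimes P$ satisfies $\Gamma=GN$ and $N\cap G=L$.

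\emph{Step 1: $\bL$ is a Levi complement of an $N$-stable parabolic subgroup.} It suffices to show that $\bL$ equals $\bL_1=C_\bG((Z(\bL)^N)^\circ)$. Regard $s$ as a character $\theta$, of order prime to $p$, of the cocharacter lattice of a maximal torus of $\bL$. Since $s$ is isolated in $\bL^*$ and the types are classical, $\theta^2$ is trivial on the coroots of $\bL$. It therefore defines an $N$-invariant character of the cocharacter lattice $Y_0$ of $\bL/[\bL,\bL]$.

Let $Y_1\le Y_0$ be spanned by the images of the coroots of $\bL_1$. By the definition of $\bL_1$, the $p$-group $N/L$ has no nonzero fixed point in $Y_1$. So the sum over $N/L$ annihilates $Y_1$, and hence $\theta^2$ is trivial on $Y_1$.

If $p=2$, then $\theta$ is trivial on the coroots of $\bL_1$, so $\bL_1=\bL$. Let $p$ be odd. As $\theta$ takes only the values $\pm1$ on these coroots, $\bL$ has corank at most one in each simple factor of $\bL_1$. So $\QQ\otimes Y_1$ is a direct sum of lines permuted by $N/L$. A group of odd order has a nonzero fixed vector in such a sum, unless the sum is zero. Again $\bL_1=\bL$.

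\emph{Step 2: the bimodule.} Let $\bV$ be the unipotent radical of this parabolic subgroup, and put $Y=\{g\bV:\cL(g)\in\bV F(\bV)\}$. The group of pairs $(x,y)\in\Gamma\times N$ with $xy^{-1}\in G$ acts on $Y$ by $g\bV\mapsto xgy^{-1}\bV$. Put $C=G\Gamma_c(Y)e_s^L$. By~\cite{BR} and~\cite[Theorem 1.1]{BDR}, the complex $C$ has a single nonzero cohomology module $M$. This induces a Morita equivalence between $B$ and a block $c$ of $kLe_s^L$, and the two blocks share a defect group.

It follows that $X=\Hom_{kG}(M,kGj)$ is an indecomposable $kN$-module. Its restriction to $L$ is projective, lies in $c$, and has length $\lambda(j)$. Moreover $X$ is a summand of $\Hom_{kG}(M,kG)\cong M^*$. Here $y\in N$ acts on $M$ as $(\bar y,y)$, where $\bar y$ is the image of $y$ in $P$. We let $N$ act on $Y$ and $C$ in the same way.

\emph{Step 3: the source of $X$.} Let $Q\le N$ be a $p$-subgroup. Apply~\cite[\S3.A]{BDR} to the group $\bG\rtimes P$. It shows that $Y^Q$ is a possibly empty union of copies of the Deligne--Lusztig variety of $(\bG^Q)^\circ$ attached to $\bV^Q$. By~\cite[Proposition 4.11, Theorem 4.14]{BDR}, $\Br_Q(e_s^L)$ is a sum of idempotents of series of $(\bL^Q)^\circ$ which are regular in $(\bG^Q)^\circ$. That is, the connected centralizer of the corresponding semisimple element lies in the dual Levi subgroup. By~\cite[Th\'eor\`eme 11.7]{BR}, the cohomology of $C(Q)$ therefore vanishes outside degree
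\[
\dim\bV^Q-\dim(\bV\cap F(\bV))^Q=\dim E^Q,\qquad E=\Lie\bV/\Lie(\bV\cap F(\bV)).
\]
Let $R$ be a vertex of $X$, with source $V$. As $r\neq p$, the $R$-module $E$ lifts to a complex representation whose fixed spaces have the same dimensions. Let $\Sigma$ be the reduced chain complex of its one-point compactification, for an equivariant triangulation. Then $\Sigma$ is a complex of permutation $kR$-modules. The only cohomology of $\Sigma(Q)$ is $k$, in degree $-2\dim E^Q$.

Hence all Brauer constructions of the complexes of $kR$-modules $C\otimes C^*$ and $C\otimes C\otimes\Sigma$ have cohomology only in degree $0$. By Lemma~\ref{complex}(iii), $M\otimes M^*$ and $M\otimes M$ are permutation $kR$-modules. So $V$ is an endopermutation module with vertex $R$, and $2[V]=0$. In particular $\dim V$ is prime to $p$. Since $V$ is projective over $R\cap L$, we get $R\cap L=1$. Thus $|R|\le|P|$, and $\dim V$ is bounded.

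Finally, $X$ is a summand of $\Ind_R^NV\cong\Ind_{LR}^N(kL\otimes V)$. So it is a summand of $\Ind_{LR}^N(kLj'\otimes V)$ for some local $j'\in(kLc)^R$, and $\lambda(j)\le|P|\dim V\cdot\lambda(j')$.
\end{proof}

\begin{corollary}\label{classical}
The blocks of the groups $\bar K$ of classical type, in characteristic other than $p$, are $\lambda$-bounded.
\end{corollary}

\begin{proof}
By Corollary~\ref{smallrank} we may assume that the rank is at least $5$. Let $j$ be a local idempotent of $k\bar K$, and put $Z=O_p(Z(K))$. The group $P$ acts on $G=\bG_n^F$ by standard automorphisms. Apply in turn Lemma~\ref{down} to $\bar K\lhd G/Z$, then Lemma~\ref{central}, then Lemma~\ref{weil} and Proposition~\ref{jordan}. This bounds $\kappa(j)$ in terms of $\kappa(j')$, where $j'$ is local in an isolated block $c$ of $L=\bL^F$.

Put $L'=[\bL,\bL]^F\le K$. The block $c$ shares a defect group with a block of $G$ covering the given block of $K$. So the blocks of $L'/(Z\cap L')$ below $c$ have defect groups of order at most $d(j)$. Apply Lemma~\ref{central} to $Z\cap L'$, then Lemma~\ref{up}, and then Lemma~\ref{central} again. This bounds $\kappa(j')$ in terms of $\kappa(j'')$, where $j''$ is a local idempotent for
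\[
L'/O_p(Z(L'))=\bar K_1\times\dots\times\bar K_t
\]
with $d(j'')\le d(j)$. The block of $j''$ is a product of isolated blocks, and at most $\log_pd(j)$ of them have positive defect. These are covered by Proposition~\ref{isolated} or Corollary~\ref{smallrank}. The product of all the others is a single block of defect zero, to which Theorem~\ref{torsion} applies. By Lemma~\ref{product}, $\lambda(j'')$ is bounded.
\end{proof}

\section{Puig's conjecture for arbitrary defect groups}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{reduce} and (L1), we must show that the blocks of quasisimple groups $L$ with $p\nmid|Z(L)|$ are $\lambda$-bounded. We may ignore finitely many groups. By Theorem~\ref{torsion} we may also ignore blocks of defect zero.

Suppose that $L/Z(L)=A_n$ with $n\ge8$. If $p$ is odd, then $P$ acts by inner automorphisms. Conjecture~\ref{conj} holds for the alternating groups and their double covers~\cite{Ke96,Ke02}, so (L3) applies. If $p=2$, then $L=A_n$, and Lemma~\ref{down} takes us to $S_n$, on which $P$ acts by inner automorphisms. Conjecture~\ref{conj} holds for symmetric groups~\cite{Pu94}, so (L3) applies again.

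In the remaining cases $L$ is the quotient of a group $\bar K$ of Lie type by a central $p'$-subgroup. Its blocks are blocks of $\bar K$, and its automorphisms lift. In characteristic $p$, every block of positive defect has the Sylow $p$-subgroups as defect groups~\cite[Theorem 6.18]{CE04}. So a bound on the defect leaves only finitely many groups. In characteristic other than $p$, Corollary~\ref{smallrank} covers the exceptional types and Corollary~\ref{classical} covers the classical types.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{puig}]
Combine Theorem~\ref{main} with Proposition~\ref{rigid}.
\end{proof}

\end{document}
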